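# The local–global principle for projective homogeneous varieties over p-adic function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colliot-Thélène, Parimala and Suresh conjectured that projective homogeneous varieties over the function field of a p-adic curve satisfy the local–global principle for discrete valuations. Gille and Parimala proved this away from the bad primes of the group, using loop torsors. We prove it for every group and every prime. We also show that the index of a central simple algebra over any semiglobal field is determined by the divisorial completions.

## 1. Introduction

Let $K$ be a complete discretely valued field with residue field $k$, and let $F$ be the function field of a smooth projective geometrically integral $K$-curve. A valuation of $F$ is *divisorial* if it comes from a codimension one point of a regular proper model over $\mathcal O_K$.

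For $K$ a $p$-adic field, Conjecture 1 of [CPS] asserts that a projective homogeneous $F$-variety with points over all completions at discrete valuations has an $F$-point. The main known cases are:

- quadrics, for $p\ne2$ [CPS];
- generalized Severi–Brauer varieties of algebras of degree prime to $p$ [RS];
- all groups $G$ such that $p$ does not divide the order of the automorphism group of the root system, and groups with good reduction over a smooth model (Gille–Parimala [GP]).

The condition on $p$ in [GP] excludes $p=2$ for every nontrivial semisimple group, all $p\le n+1$ in type $A_n$, and all $p\le7$ in types $E_7$ and $E_8$. It comes from the use of loop torsors. Chernousov, Gille and Pianzola [CGPi] developed that theory in positive characteristic with this application in view. They also showed that toral torsors need not be loop torsors at bad primes, already for $\mathrm{PGL}_p$.

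We prove the whole conjecture.

**Theorem A.** *Let $K$ be a finite extension of $\mathbb Q_p$, for any prime $p$. Let $Y$ be a projective homogeneous variety under a connected linear algebraic $F$-group. If $Y(F_v)\ne\emptyset$ for every divisorial valuation $v$, then $Y(F)\neq\emptyset$.*

In particular, the Hasse–Minkowski theorem holds for quadratic forms in at least three variables over function fields of dyadic curves. For algebras, we need no hypothesis on $K$.

**Theorem B.** *Let $K$ be any complete discretely valued field and $A$ a central simple $F$-algebra. Then $\operatorname{ind}A=\operatorname{lcm}_v\operatorname{ind}A_{F_v}$, where $v$ runs over the divisorial valuations.*

**Corollary C.** *If $k$ is algebraically closed, then period equals index over $F$.*

This is a mixed characteristic analogue of de Jong's theorem for surfaces. In mixed characteristic it was known for periods prime to $p$ [HHK, Li], and for $p=2,3$ by Artin's theorem on $C_2$ fields. For general $p$ the known bound was $\operatorname{ind}\mid\operatorname{per}^2$ [PS].

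Our starting point is the following patching theorem.

**Theorem 1.1** ([GP, §§1 and 4]). *For arbitrary $K$, a variety of parabolic subgroups of a reductive $F$-group has an $F$-point if it has an $F_w$-point for every rank one valuation $w$ of $F$.*

The problem is therefore to produce points at the non-divisorial valuations. We control wild ramification there by two Riemann–Roch counts. The first turns a limit valuation on a division algebra into a divisorial one (§3). The second shows that root groups have no defect at a monomial valuation (§4). As a result, rational points are detected by a finite configuration in the Bruhat–Tits building, and this configuration survives a small change of the valuation (§6).

Section 3 is inspired by MacLane's key polynomials. Comparing a function field with its reduction through Riemann–Roch is classical; see [GMP]. For field extensions, Lemma 4.1 is a case of the generalized stability theorem [Ku]. Lemma 6.1 is in the spirit of [Du]. We do not treat Conjecture 2 of [CPS], on torsors under simply connected groups.

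## 2. Valuations

In §§2–4, $F/K$ is any function field in one variable and $C$ is its regular projective curve. Let $\pi$ be a uniformizer, with $v_K(\pi)=1$. Write $F_w^h$ for the henselization at $w$. If $w$ has rank one, a smooth $F$-variety has an $F_w$-point if and only if it has an $F_w^h$-point.

The divisorial valuations are the nontrivial ones that are trivial on $K$, together with the extensions of $v_K$ whose residue field is transcendental over $k$. Hence the hypothesis of Theorem A passes to finite extensions of $F$. Any other rank one valuation $w$ is of one of three kinds.

- **Foreign:** $w|_K$ is nontrivial and inequivalent to $v_K$. By F. K. Schmidt's theorem, the $w$-completion of $K$ is algebraically closed. So $F_w$ contains a compositum of $F$ and $\bar K$, which is a $C_1$ field.
- **Limit:** $w$ extends $v_K$, has values in $\mathbb Q$, and has residue field algebraic over $k$.
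- **Monomial:** $w$ extends $v_K$ and takes an irrational value. Then its value group is isomorphic to $\mathbb Z^2$ and its residue field is finite over $k$.

A *flag valuation* is the rank two composite of a divisorial valuation extending $v_K$ with a nontrivial $k$-valuation of its residue field.

A valuation $\nu$ of $F$, of any rank, extends to a central division algebra $D$ if and only if $D\otimes F_\nu^h$ is a division algebra [Mo].

We write $\operatorname{gr}$ for associated graded objects. In a *graded division ring* every nonzero homogeneous element is invertible, and graded modules over such a ring are free. Dimensions of graded spaces are taken over $\operatorname{gr}K=k[\pi^{\pm1}]$ unless stated otherwise. Every ultrametric norm on a finite-dimensional $K$-space $V$ has an orthogonal basis, so
$$\dim\operatorname{gr}V=\dim_KV.\tag{2.1}$$

## 3. Division algebras at limit valuations

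**Proposition 3.1.** *Let $D$ be a central division $F$-algebra. If some limit valuation $w$ of $F$ extends to $D$, then some flag valuation of $F$ extends to $D$.*

*Proof.* Choose an $F$-basis $1=e_1,\dots,e_r$ of $D$ and a divisor $\mathfrak a>0$ on $C$ such that the structure constants lie in $H^0(\mathfrak a)$. For $m\ge1$ put
$$V_m=\bigoplus_j H^0((m-1)\mathfrak a)\,e_j .$$
Then $1\in V_1$ and $V_aV_b\subset V_{a+b}$. The union $\Lambda$ of the $V_m$ is a finitely generated $K$-algebra, and $D$ is a central localization of $\Lambda$.

Put $W_m=\operatorname{gr}_wV_m$. By Riemann–Roch and (2.1), there are positive integers $N,c$ with
$$|\dim W_m-Nm|\le c\quad\text{for all }m .$$
Fix $i$ with $N(i-1)>4c$, and put $b=N+3c$. Then $\dim W_i>b$.

The ring $\operatorname{gr}_wD$ is finite over the central subring $\operatorname{gr}_wF$, which is a union of finite-dimensional graded fields. Hence each $W_m$ generates a finite-dimensional graded division algebra $\mathcal D_m$. Since $\dim W_m\to\infty$, there are arbitrarily large $m$ with $W_{m+1}\not\subset\mathcal D_m$.

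Fix such an $m$, large enough for all that follows. Put $\mathcal D=\mathcal D_m$, and choose a homogeneous $\theta\in W_{m+1}\setminus\mathcal D$. All $O(1)$ terms are independent of $m$.

**Step 1: $\mathcal D\subset W_{m+O(1)}$.** Put $H_j=W_j\cap\mathcal D$. Since $\mathcal D\cap\mathcal D\theta=0$, we have $H_{2m}\oplus W_m\theta\subset W_{2m+1}$. Therefore
$$\dim H_{2m}-\dim W_m\le b .$$
So two consecutive terms of the chain
$$W_m=H_m\subset H_{m+i}\subset\dots\subset H_{m+(b+1)i}\subset H_{2m}$$
with indices differing by $i$ coincide. Call their common value $H$. Then $HW_i\subset H$, so $H$ is a right $\mathcal D_i$-module.

Let $x\in W_m$ be homogeneous. Since $H+xW_m\subset H_{2m}$,
$$\dim(H+xH)\le\dim H_{2m}+\dim(H/W_m)\le\dim H+b .$$
Thus $(H+xH)/H$ is a graded right $\mathcal D_i$-module of dimension less than $\dim\mathcal D_i$, so it is zero. Hence $H$ is a left ideal of $\mathcal D$ containing $1$, and $H=\mathcal D$.

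**Step 2: a new filtration.** Put $n=2m-2i$. As $m$ is large, $\mathcal D\subset W_n$ and $V_n$ generates $\Lambda$. Choose a $w$-orthogonal $K$-basis $(x_j)$ of $V_n$. Let $\Lambda^\gamma$ be the $\mathcal O_K$-span of the products
$$\pi^hx_{j_1}\cdots x_{j_s}\quad(h\in\mathbb Z)\qquad\text{with}\quad h+w(x_{j_1})+\dots+w(x_{j_s})\ge\gamma .$$
For $x\neq0$ put $v(x)=\max\{\gamma:x\in\Lambda^\gamma\}$. This is a $K$-norm with values in a discrete subgroup of $\mathbb Q$. It satisfies $v(xy)\ge v(x)+v(y)$ and $v\le w$, with $v=w$ on $V_n$.

Put $\mathcal G=\operatorname{gr}_v\Lambda$ and $\mathcal G_j=\operatorname{gr}_vV_j$. Then $\dim\mathcal G_j=\dim W_j$ by (2.1), and $\mathcal G_n$ generates $\mathcal G$. The natural linear bijection $\iota:W_n\to\mathcal G_n$ satisfies
$$\iota(x)\iota(y)=\iota(xy)\qquad(x\in W_j,\ y\in W_{j'},\ j+j'\le n).$$

We claim that $\iota$ is multiplicative on $\mathcal D$. We use the following fact:

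$(*)$ If graded subspaces $U,U'\subset\mathcal D$ satisfy $\dim U+\dim U'>\dim\mathcal D$, then $U'U$ spans $\mathcal D$.

Indeed, for every nonzero homogeneous linear form $\ell$ on $\mathcal D$, the pairing $\ell(xy)$ is nondegenerate, so $\ell$ cannot vanish on $U'U$.

Take $U=W_{m-i}$, which has codimension $O(1)$ in $\mathcal D$ by Step 1. Let $x\in U$ be homogeneous and nonzero, and put $U'=U\cap x^{-1}U$. For $y\in U'$ and $z\in U$,
$$\iota(x)\iota(yz)=\iota(x)\iota(y)\iota(z)=\iota(xy)\iota(z)=\iota(xyz).$$
By $(*)$ we get $\iota(x)\iota(d)=\iota(xd)$ for all $d\in\mathcal D$. By $(*)$ again, $U$ generates $\mathcal D$, and the claim follows. From now on we regard $\mathcal D$ as a subalgebra of $\mathcal G$, and $\theta$ as an element of $\mathcal G\setminus\mathcal D$.

**Step 3: $\mathcal G$ is a skew polynomial ring.** Suppose that a homogeneous $\psi\in\mathcal G_n$ lies outside $\mathcal D+\mathcal D\theta$. Then $1,\theta,\psi$ are left independent over $\mathcal D$, so
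$$W_m\oplus W_{m-i-1}\theta\oplus W_i\psi\subset\mathcal G_{2m-i}.$$
Taking dimensions gives $N(2m-1)-3c\le N(2m-i)+c$, contrary to the choice of $i$. Hence $\mathcal G_n\subset\mathcal D+\mathcal D\theta$.

In particular, $\theta W_{n-m-1}\subset\mathcal D+\mathcal D\theta$. By $(*)$, the space $W_{n-m-1}$ generates $\mathcal D$, so $\mathcal D\oplus\mathcal D\theta$ is a $\mathcal D$-bimodule. Thus
$$\theta d=\tau(d)\theta+\partial(d)\qquad(d\in\mathcal D)$$
for a graded automorphism $\tau$ and a $\tau$-derivation $\partial$, and $\mathcal G=\sum_j\mathcal D\theta^j$. A homogeneous left linear relation among the $\theta^j$ would make $\mathcal G$ finite-dimensional, whereas $\dim\mathcal G_j\to\infty$. Therefore $\mathcal G=\mathcal D[\theta;\tau,\partial]$.

Products of nonzero homogeneous elements of this ring are nonzero, and their $\theta$-degrees add. Writing $\operatorname{in}_v$ for the initial form, it follows that
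$$\nu(x)=\bigl(v(x),-\deg_\theta\operatorname{in}_v(x)\bigr)\in\mathbb Q\times\mathbb Z$$
is a valuation on $\Lambda$ for the lexicographic order. It extends to $D$. Its value group has rank two, and so does the finite index subgroup $\nu(F^\times)$. Since $\nu|_K=(v_K,0)$, the valuation $\nu|_F$ is a flag valuation. ∎

## 4. Monomial valuations

Let $w$ be monomial, with value group $\Gamma$ and residue field $k_w$. Put $E=F_w^h$.

### 4.1. Absence of defect

Let $U$ be the $F$-group $\mathbb A^{d_1}\times\mathbb A^{d_2}$ with law
$$(x,z)(x',z')=(x+x',\,z+z'+\beta(x,x')),$$
where $\beta$ is bilinear. Put $\delta_t(x,z)=(tx,t^2z)$. Let $f\in F[U]$ satisfy $f\circ\delta_t=t^df$ with $d>0$. Fix $c\in\mathbb R$, and put
$$\varphi(u)=w(f(u))/d+c\qquad(u\in U(E)).$$
Assume that $\varphi(u)<\infty$ for $u\ne1$, and that each $U_\gamma=\{\varphi\ge\gamma\}$ is a subgroup. Write $U_{\gamma+}=\{\varphi>\gamma\}$.

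**Lemma 4.1.** *Suppose that $k$ is finite or $d_2=0$. There are real numbers $\alpha_i,\alpha'_j$ and an isomorphism of $F$-varieties $\psi:\mathbb A^{d_1+d_2}\to U$, linear if $d_2=0$, such that on $E$-points*
$$\varphi(\psi(t,s))=\min_{i,j}\bigl(w(t_i)+\alpha_i,\ \tfrac12w(s_j)+\alpha'_j\bigr).$$
*If $k$ is finite, then*
$$\prod_{\gamma\in\mathbb R/\Gamma}[U_\gamma:U_{\gamma+}]=|k_w|^{d_1+4d_2}.\tag{4.1}$$

*Proof.* Let $V_\gamma$ be the image of $U_\gamma$ in $E^{d_1}$, and put $Z_\gamma=U_\gamma\cap(0\times E^{d_2})$. For $t\in E^\times$ we have
$$tV_\gamma=V_{\gamma+w(t)},\qquad tZ_\gamma=Z_{\gamma+w(t)/2}.$$
So $\bigoplus V_\gamma/V_{\gamma+}$ and, after doubling degrees, $\bigoplus Z_\gamma/Z_{\gamma+}$ are graded vector spaces over $\operatorname{gr}E$. Let $r_1,r_2$ be their dimensions over $\operatorname{gr}E$. Lifts of a homogeneous basis are linearly independent, so $r_i\le d_i$.

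Let $\ell$ denote $\log_{|k|}$ of the cardinality if $k$ is finite, and the $\mathcal O_K$-length otherwise. Since $[\frac12\Gamma:\Gamma]=4$,
$$\sum_{\gamma\in\mathbb R/\Gamma}\ell(U_\gamma/U_{\gamma+})=[k_w:k](r_1+4r_2).\tag{4.2}$$

Choose a divisor $\mathfrak a>0$ such that the coefficients of $\beta$ and $f$ lie in $H^0(\mathfrak a)$. Consider the subgroup
$$U(m)=H^0(m\mathfrak a)^{d_1}\times H^0((2m+1)\mathfrak a)^{d_2}.$$
The groups $U(m)_\gamma=U(m)\cap U_\gamma$ are bounded and open in this finite-dimensional $K$-space. For $d_2=0$ this holds because $\varphi$ is a norm. For finite $k$ it holds because $(U(m)\setminus\{1\})/\delta_\pi^{\mathbb Z}$ is compact.

We have $\delta_\pi U(m)_0=U(m)_1$. Computing the determinant of $\delta_\pi$, and using Haar measure when $k$ is finite, gives
$$\ell\bigl(U(m)_0/U(m)_1\bigr)=(d_1+4d_2)\,m\deg\mathfrak a+O(1).$$
Let $S_m$ be the set of values of $\varphi$ on $U(m)$ that lie in $[0,1)$. Filtering the left side by these values, we obtain
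$$(d_1+4d_2)\,m\deg\mathfrak a\le\sum_{\gamma\in S_m}\ell(U_\gamma/U_{\gamma+})+O(1).\tag{4.3}$$

We now bound the number of elements of $S_m$ in a coset of $\Gamma$. Put $e=[\Gamma\cap\mathbb Q:\mathbb Z]$, and let $\rho:\Gamma\to\mathbb Z$ be a surjection with kernel $\Gamma\cap\mathbb Q$. Suppose that $\gamma,\gamma'\in S_m$ lie in one coset and that $\rho(\gamma-\gamma')\ne0$. Then $d(\gamma-\gamma')=w(T)$ for some $T=f(u)/f(u')$ with $u,u'\in U(m)$.

As $w(T)$ is irrational, $K(T)$ has value group $\mathbb Z+\mathbb Zw(T)$ and residue field $k$. Also $f(U(m))\subset H^0((dm+O(1))\mathfrak a)$. The fundamental inequality therefore gives
$$[k_w:k]\,e\,d\,|\rho(\gamma-\gamma')|\le[F:K(T)]\le dm\deg\mathfrak a+O(1).$$
Each coset of $\ker\rho$ has $e$ elements in $[0,1)$. So each coset of $\Gamma$ contains at most $m\deg\mathfrak a/[k_w:k]+O(1)$ elements of $S_m$. Letting $m\to\infty$ in (4.3) and using (4.2), we get $d_1+4d_2\le r_1+4r_2$. Hence $r_i=d_i$, and (4.1) follows.

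Lift homogeneous bases of the two graded spaces to elements $u_i\in U_{\alpha_i}$ and $z_j\in Z_{\alpha'_j}$. By density they can be taken $F$-rational. Put
$$\psi(t,s)=\prod_i\delta_{t_i}(u_i)\cdot\Bigl(\sum_js_jz_j\Bigr).$$
This is an isomorphism of varieties. If $\gamma$ is the minimum in the statement, then $\psi(t,s)\in U_\gamma$. If some $t_i$ attains the minimum, the image of $\psi(t,s)$ in $V_\gamma/V_{\gamma+}$ is nonzero. Otherwise $\psi(t,s)\in U_{\gamma+}(Z_\gamma\setminus Z_{\gamma+})$. In both cases its value is $\gamma$. ∎

### 4.2. Perturbations

Start from a regular proper model and blow up the centre of $w$ repeatedly. The local rings at the successive centres have union $\mathcal O_w$ [Ab].

Let $\Sigma\subset F^\times$ be a finite set, enlarged so that it contains $\pi$ and $w(\Sigma)$ generates $\Gamma$. By embedded resolution of curves, every sufficiently late local ring $R$ has residue field $k_w$ and regular parameters $x,y$ such that each element of $\Sigma$ is a unit times a Laurent monomial in $x,y$. Then $w(x),w(y)$ form a basis of $\Gamma$. Enlarging $\Sigma$ and $R$, we can also make any finite set of positive elements of $\Gamma\otimes\mathbb Q$ nonnegative combinations of $w(x),w(y)$.

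Let $\lambda$ be a homomorphism from $\Gamma$ to $\mathbb R$, or to lexicographic $\mathbb Z^2$, that is positive on $w(x)$ and $w(y)$. Let $w_\lambda$ be the monomial valuation of $R$ giving $x,y$ the weights $\lambda w(x),\lambda w(y)$. It has the following properties.

- $w_\lambda=\lambda\circ w$ on $\Sigma$.
- If $\lambda$ is injective, then $\operatorname{gr}_{w_\lambda}F=k_w[x^{\pm1},y^{\pm1}]=\operatorname{gr}_wF$, and the elements of $\Sigma$ keep their initial forms.
- For real $\lambda$ and fixed $a\in F^\times$, the value $w_\lambda(a)$ is continuous in $\lambda$. If the two weights are commensurable, $w_\lambda$ is divisorial.
- If $x$ divides $\pi$, the weights $(1,0),(0,1)$ give a flag valuation.

**Lemma 4.2.** *Let $D$ be a finite-dimensional $F$-algebra, not necessarily central, such that $D\otimes F_w^h$ is a division ring. If $R$ is late enough, then $D\otimes F_{w_\lambda}^h$ is a division ring for every injective $\lambda$ as above.*

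*Proof.* Apply Lemma 4.1 to the additive group of $D$, with $f$ the norm. This gives an orthogonal basis $(e_i)$ for the valuation of $D$. The structure constants satisfy
$$w(c_{ijl})+w(e_l)\ge w(e_i)+w(e_j).$$
Put the nonzero $c_{ijl}$ in $\Sigma$, and choose $R$ so that every $\lambda$ preserves these inequalities. Then
$$\sum a_ie_i\mapsto\min_i\bigl(w_\lambda(a_i)+\lambda w(e_i)\bigr)$$
defines a ring filtration on $D\otimes F^h_{w_\lambda}$. Its graded ring has the same structure constants as $\operatorname{gr}_wD$, so it has no homogeneous zero divisors. Hence $D\otimes F^h_{w_\lambda}$ is a finite-dimensional domain. ∎

## 5. Proof of Theorem B, and the limit case of Theorem A

Proposition 3.1 and Lemma 4.2 give the following.

**Proposition 5.1.** *Let $w$ be a limit or monomial valuation, and $D$ a central $F$-algebra such that $D\otimes F_w^h$ is a division algebra. Then $D\otimes F_\nu^h$ is a division algebra for some flag valuation $\nu$.*

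*Proof of Theorem B.* Let $n$ be the least common multiple in the statement. It divides $\operatorname{ind}A$. By Theorem 1.1 for generalized Severi–Brauer varieties, it suffices to show that $\operatorname{ind}A_{F_w}$ divides $n$ for every rank one $w$. This is clear if $w$ is divisorial or foreign.

Otherwise, choose a finite extension $F_1\subset F_w^h$ of $F$ such that the division algebra $D$ equivalent to $A_{F_1}$ stays division over $F_w^h$. By Proposition 5.1, $D$ stays division over the henselization of $F_1$ at a flag valuation, and hence at its divisorial coarsening. Let $v$ be the restriction of this coarsening to $F$. Then $\operatorname{ind}A_{F_w}=\deg D$ divides $\operatorname{ind}A_{F_v}$. ∎

We next use a theorem of Chipchakov.

**Theorem 5.2** ([Ch, Corollary 2.5]). *Let $\Phi$ be a henselian discretely valued field with residue field $\kappa$. Assume that:*

- *$[\kappa:\kappa^p]\le p$ if $\operatorname{char}\kappa=p>0$;*
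- *period equals index over $\kappa$;*
- *every cyclic extension of $\kappa$ of prime degree $\ell$ splits every central division $\kappa$-algebra of degree $\ell$.*

*Then period equals index over $\Phi$.*

*Proof of Corollary C.* The residue field of a divisorial valuation is either a finite extension of $K$ or a function field in one variable over $k$. It is $C_1$ by Lang or Tsen, so Theorem 5.2 applies to $F_v$. Now use Theorem B. ∎

**From now on $K$ is $p$-adic.** Following [BCS], call a field $\Omega$ of characteristic zero *good* if:

1. $\operatorname{cd}\Omega\le2$;
2. period equals index over every finite extension of $\Omega$;
3. $H^1(\Omega,H)=1$ for every semisimple simply connected $\Omega$-group $H$.

For a projective homogeneous variety $X$ over a field $L$ of characteristic zero, $\operatorname{Pic}\bar X$ has a basis permuted by the Galois group. This basis defines an étale $L$-algebra $L_X$. The elementary obstruction of $X$ amounts to a class $\alpha_X\in\operatorname{Br}L_X$, given by Tits algebras. The class is compatible with field extension and vanishes if $X(L)\ne\emptyset$. Conversely, by [BCS, Theorem 3.8]:
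$$\text{if $L$ is good and $\alpha_X=0$, then }X(L)\neq\emptyset.\tag{5.1}$$

**Proposition 5.3.** *If $w$ is a limit valuation, then $F_w^h$ is good. If $w$ is monomial, then $F_w^hK^{\mathrm{nr}}$ is good.*

*Proof.* Call the field $\Omega$.

*Period and index.* A central division algebra over a finite extension of $\Omega$ descends, with the same period, to a subfield $F_1$ finite over $F$. By Proposition 5.1 it stays division over $F_{1,\nu}^h$ for some flag valuation $\nu$. This field is henselian for a discrete valuation whose residue field is the henselization of a global function field at a place. Local class field theory gives the hypotheses of Theorem 5.2. So the degree of the algebra divides its period.

*Cohomological dimension.* In the monomial case, $\Omega$ is algebraic over $K^{\mathrm{nr}}(T)$, so $\operatorname{cd}\Omega\le2$.

In the limit case, finite extensions of $\Omega$ are fields of the same kind. It therefore suffices to prove $H^3(\Omega,\mathbb Z/\ell)=0$ for each prime $\ell$ with $\mu_\ell\subset\Omega$. Put $L=\Omega\cap\bar K$ and $\Omega_1=\Omega\bar K$. Since $\operatorname{cd}L\le2$ and $\operatorname{cd}\Omega_1\le1$, the Hochschild–Serre spectral sequence gives
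$$H^3(\Omega,\mathbb Z/\ell)\cong H^2(L,\Omega_1^\times/\ell).$$

The field $\Omega_1$ has the same value group and residue field as $\bar K$, so $\Omega_1^\times/\ell$ is generated by principal units. A given class comes from a finite submodule, which is spanned by principal units of $\Omega L'$ for some finite extension $L'/L$. Corestriction from $L'$ to $L$ is surjective in degree two. So the class is a sum of corestrictions of products $(u)\cup\beta$, with $u$ a principal unit of $\Omega L'$ and $\beta\in\operatorname{Br}(L')[\ell]$.

By local class field theory, $\beta=\chi\cup(b)$ with $\chi$ unramified. Principal units are norms from unramified extensions, so $(u)\cup\chi=0$.

*Simply connected groups.* For groups without $E_8$ factors, condition 3 follows from conditions 1 and 2 by [CGPa, Theorem 1.2]. It remains to treat the split group $E_8$ over $\Omega$; the same argument applies over finite extensions.

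Let $\Omega'$ be the union of all towers of cyclic extensions of $\Omega$ of degrees $2,3,5$. For $\ell\in\{2,3,5\}$, the group $\Omega'^\times$ is $\ell$-divisible, and we claim $\operatorname{cd}_\ell\Omega'\le1$. If $\ell\ne p$, this holds because the value group is $\ell$-divisible and the residue field is algebraic over $\mathbb F_p$. If $\ell=p$, the completion of $\Omega'$ is perfectoid, so its Galois group is that of a field of characteristic $p$ [Sc].

As $2,3,5$ are the torsion primes of $E_8$, we get $H^1(\Omega',E_8)=1$ [Se, §4]. Gille's theorem [Gi] says that, over a field of characteristic zero and cohomological dimension at most two, an $E_8$-torsor split by a cyclic extension of degree $2$, $3$ or $5$ is trivial. Descending a finite tower gives $H^1(\Omega,E_8)=1$. ∎

Now let $Y$ satisfy the hypothesis of Theorem A. We may assume that it is a variety of proper parabolic subgroups of a semisimple group $G$. Theorem B, applied to the factors of $F_Y$, gives $\alpha_Y=0$.

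By (5.1) and Proposition 5.3, $Y(F_w)\ne\emptyset$ for every limit valuation $w$. The same holds for foreign $w$, since $G_{F_w}$ is then quasi-split by Steinberg's theorem. By Theorem 1.1, only the monomial valuations remain.

## 6. The monomial case of Theorem A

Fix a monomial valuation $w$, and put $E_0=F_w^h$. We may replace $F$ by any finite extension inside $E_0$. Enlarging $K$ inside $E_0$, we assume $k_w=k$.

### 6.1. The building

Let $S$ be a maximal split torus of $G$ over $\breve E=E_0K^{\mathrm{nr}}$, and let $M$ be its centralizer. Each Galois orbit in the Dynkin diagram of $M^{\mathrm{der}}$ defines a variety $X_i$ of parabolic subgroups whose geometric Picard group has that orbit as a basis. As $M^{\mathrm{der}}$ is anisotropic, $X_i(\breve E)=\emptyset$. By (5.1) and Proposition 5.3, $\alpha_{X_i}$ is the class of a noncommutative division $\breve E$-algebra $D_i$.

Choose a finite unramified extension $K_1/K$ such that $S$ is defined and split over $E=E_0\otimes_KK_1$, and such that the $X_i$, the $D_i$ and the equalities $\alpha_{X_i}=[D_i]$ descend to $E$. Let $D_0$ be a finite Galois extension of $E$ splitting the connected centre of $M$. Put
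$$\Delta=\operatorname{Gal}(K_1/K),\qquad\tilde F=F\otimes_KK_1 .$$
Let $Y_S\subset Y(E)$ be the finite set of parabolics containing $S$. It is nonempty, because $Y(\breve E)\ne\emptyset$ by (5.1).

The letters $a,b$ will denote nondivisible roots of $S$, with root groups $U_a,U_b$. Over a field complete for a real valuation, the root datum of a semisimple group has a compatible valuation [MSV]. Restricting from the completion gives such a valuation $(\varphi_a)$ over $E$.

We recall what compatibility means. For $u\in U_a(E)\setminus\{1\}$, let $m(u)$ be the element of $U_{-a}(E)\,u\,U_{-a}(E)$ normalizing $S$. It acts on the apartment $\mathcal A$ of $S$ as the reflection in the wall $a+\varphi_a(u)=0$. An element $z\in M(E)$ acts as the translation on which each $E$-character $\chi$ of $M$ takes the value $-w(\chi(z))$. One has
$$\varphi_{s_a(b)}\bigl(m(u)u'm(u)^{-1}\bigr)=\varphi_b(u')-\langle b,a^\vee\rangle\varphi_a(u).\tag{6.1}$$

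We need a formula for $\varphi_a$. Write $\mathfrak u_a=\operatorname{Lie}U_a$. For $g$ in the group generated by $M$ and $U_{\pm a}$, put
$$f_a(g)=\det\bigl(\mathrm{pr}\circ\operatorname{Ad}g:\mathfrak u_{-a}\to\mathfrak u_a\bigr),$$
computed in fixed bases. This function is bi-invariant under $U_{-a}$. For $z\in M$ we have $f_a(zg)=\chi_a(z)f_a(g)$, where $\chi_a=\det\operatorname{Ad}|_{\mathfrak u_a}$. Hence
$$f_a(u)/f_a(u_0)=\chi_a\bigl(m(u)m(u_0)^{-1}\bigr).$$
The element $m(u)m(u_0)^{-1}$ translates by $(\varphi_a(u_0)-\varphi_a(u))a^\vee$. Therefore
$$\varphi_a(u)=w(f_a(u))/d_a+c_a,\qquad d_a=\langle\chi_a,a^\vee\rangle,\tag{6.2}$$
for some constants $c_a\in\mathbb R$.

In exponential coordinates, $U_a$ has the form required in §4.1, and $f_a\circ\delta_t=t^{d_a}f_a$. So **Lemma 4.1 applies to every root group**.

By (6.1) and (6.2), compatible valuations differ only by a change of origin. Thus $\Delta$ acts isometrically on the building $\mathcal B$ of $G(E)$, compatibly with its action on $G(E)$. A finite group of isometries of an $\mathbb R$-building has a fixed point, even when the building is not complete [St]. Let $o$ be a point fixed by $\Delta$. After conjugating $S$, we take $o$ as the origin of $\mathcal A$.

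Let $U_o$ be the group generated by the $U_{a,0}$. We use these standard facts [BT, §§6.4, 7.1, 7.4].

**(B1)** Any two germs of rays at $o$ lie in an apartment $g\mathcal A$ with $g\in U_o$. Moreover,
$$U_o=\prod_{a>0}U_{a,0}\prod_{a<0}U_{a,0}\cdot\bigl(U_o\cap N_G(S)(E)\bigr).$$

**(B2)** Each $U_{a,0+}$ acts trivially on the germs of rays at $o$.

**(B3)** An element $\prod u_a$ of the unipotent radical of a parabolic containing $S$ fixes $x\in\mathcal A$ if and only if $\varphi_a(u_a)+a(x)\ge0$ for all $a$. The stabilizer of $o$ is bounded.

For $y\in Y(E)$, let $\xi_y$ be the barycentre of the corresponding facet at infinity. Let $\bar y$ be the germ at $o$ of the ray to $\xi_y$. For $z\in Y_S$, let $U_z^-$ be the unipotent radical of the opposite parabolic containing $S$. Let $U^-_{z,+}$ be the product of the $U_{a,0+}$ over the roots of $U_z^-$. Then
$$\{y\in Y(E):\bar y=\bar z\}=U^-_{z,+}\,z.\tag{6.3}$$

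The inclusion $\supset$ is (B2). Conversely, suppose $\bar y=\bar z$, and let $\ell(t)=t\xi_z$ be the line through $o$ in $\mathcal A$. The negative half of $\ell$ and the ray from $o$ to $\xi_y$ together form a geodesic line $\ell'$. So $\xi_y$ is opposite to $-\xi_z$, and $y=uz$ for some $u\in U_z^-(E)$. The lines $u\ell$ and $\ell'$ agree for $t\ll0$ and both end at $\xi_y$, so they are equal. Thus $u$ fixes $\ell(t)$ for small $t>0$, and (B3) gives $u\in U^-_{z,+}$.

By (B1) and (6.3), any pair $y,y'\in Y(E)$ can be written as
$$y=guz,\quad y'=gu'z'\qquad(g\in U_o,\ \ z,z'\in Y_S,\ \ u\in U^-_{z,+},\ \ u'\in U^-_{z',+}).\tag{6.4}$$
In any such expression, $\bar y=\bar y'$ if and only if $z=z'$.

### 6.2. Lifting a fixed germ

**Lemma 6.1.** *If some $y\in Y(E)$ has a $\Delta$-fixed germ $\bar y$, then $Y(F_w)\ne\emptyset$.*

*Proof.* After conjugating $S$ by $U_o$, we may assume $\bar y=\bar z$ with $z\in Y_S$. Lemma 4.1 gives an isomorphism of varieties $\psi:\mathbb A^n_E\to U_z^-$ that identifies $U^-_{z,+}$ with the open unit ball $\mathbb B\subset E^n$ of a norm $\|t\|=\max|t_i|/r_i$. By (6.3), $\Delta$ acts on $\mathbb B$ through
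$$\sigma(\psi(t)z)=\psi(\sigma*t)z .$$

Write $\sigma(z)=u_\sigma z$ with $u_\sigma\in U^-_{z,+}$, and let $P$ be the parabolic $z$. The big cell $U_z^-P$ is the nonvanishing locus of a regular function $h$ on $G$ with $h(uq)=\chi(q)$, where $\chi$ is a character of $P$. For $t\in\mathbb B$ we have
$$\sigma(\psi(t))\,u_\sigma=\psi(\sigma*t)\,q\qquad\text{with }q\in P(E).$$
The element $q$ fixes $o$, so $|\chi(q)|=1$ by (B3). It follows that
$$(\sigma*t)_i=Q_i(\sigma t)/H(\sigma t),$$
where $Q_i$ and $H$ are polynomials and $|H|=1$ on $\mathbb B$.

Since $|E^\times|$ is dense in $\mathbb R_{>0}$, the supremum of a polynomial on $\mathbb B$ is its Gauss norm for the radii $r_i$. Hence $Q_i/H$ is a power series of Gauss norm at most $r_i$. For $t,s\in\mathbb B$, Taylor expansion gives
$$\sigma*(t+s)=\sigma*t+L_\sigma s+O(\|s\|^2).$$
Here $L_\sigma$ depends on $t$, is $\sigma$-semilinear, and has norm at most $1$. The notation $O(\varepsilon)$ means a vector of norm at most $\varepsilon$.

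Suppose that the vectors $b_\sigma=\sigma*t-t$ all have norm at most $\varepsilon<1$. Then $b_{\sigma\tau}=b_\sigma+L_\sigma b_\tau+O(\varepsilon^2)$. As $K_1/K$ is unramified, there is an $\eta\in\mathcal O_{K_1}$ of trace $1$. Put $s=\sum_\tau\tau(\eta)b_\tau$. Then $\|s\|\le\varepsilon$ and
$$L_\sigma s=s-b_\sigma+O(\varepsilon^2).$$
So $t+s$ is fixed by $\Delta$ up to $O(\varepsilon^2)$.

Starting from $t=0$ and iterating, we obtain a $\Delta$-fixed point of $Y$ over the completion of $E$. This is an $F_w$-point. ∎

### 6.3. Finding a fixed germ

We record a finite amount of data over $E$.

**(a)** The groups $S,M,U_a$, the functions $f_a$, the varieties $X_i$, and the algebras $D_i$, including $D_0$.

**(b)** For each $a$, an element $u_a\ne1$ of $U_a(E)$, together with all the elements $m(u_a)u_bm(u_a)^{-1}$.

**(c)** For each $\sigma\in\Delta$, an element $g_\sigma\in U_o$ with $\sigma\mathcal A=g_\sigma\mathcal A$, written as a word in elements of the $U_{a,0}$. The automorphism $\tilde\sigma=\operatorname{Int}(g_\sigma^{-1})\circ\sigma$ permutes the root groups and fixes $o$, so
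$$\varphi_{\tilde\sigma a}(\tilde\sigma u_a)=\varphi_a(u_a).\tag{6.5}$$
We also record the elements $\tilde\sigma u_a$.

**(d)** For each $a$, choose representatives $\gamma$ for the zero coset of $\Gamma$ and for the finitely many cosets on which $U_{a,\gamma}\ne U_{a,\gamma+}$. Use $\gamma=0$ for the zero coset. Record a set $\mathcal R_{a,\gamma}\ni1$ of representatives for $U_{a,\gamma}/U_{a,\gamma+}$, and all quotients $u^{-1}u'$ of two of its elements.

**(e)** Consider the finite set
$$Y_1=\prod_{a>0}\mathcal R_{a,0}\prod_{a<0}\mathcal R_{a,0}\cdot Y_S\subset Y(E).$$
For each $y\in Y_1$ and $\sigma\in\Delta$, record an expression (6.4) for the pair $(y,\sigma y)$. Write $g$ as a word in elements of the $U_{a,0}$, and $u,u'$ as products of elements of the $U_{a,0+}$.

Enlarge $F$ so that all these data are defined over $\tilde F$. Let $\Sigma\subset\tilde F^\times$ contain $f_a(u)$ for every nontrivial root element $u$ in the list.

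If $R$ runs through the local rings of §4.2 for $F$, then $R\otimes\mathcal O_{K_1}$ runs through those for $\tilde F$, with the same parameters. Choose $R$ late enough for $\Sigma$, and for Lemma 4.2 applied to all the $D_i$. Each $w_\lambda$ extends uniquely to $\tilde F$.

Let $\Gamma'\subset\mathbb R$ be the $\mathbb Q$-span of $\Gamma$ and the constants $c_a$. Let $\mathcal U$ be the set of $\mathbb Q$-linear maps $\lambda:\Gamma'\to\mathbb R$ that are positive on the values of the two parameters and preserve the signs of all recorded values $\varphi_a(u)$. It is open, and it contains the inclusion.

*Claim: there is an injective $\lambda\in\mathcal U$ with $Y(F^h_{w_\lambda})\ne\emptyset$.*

First choose $\lambda_0\in\mathcal U$ with commensurable weights. Then $v=w_{\lambda_0}$ is divisorial, so $Y$ has a point over some finite extension $F(\zeta)\subset F_v^h$. Scale $\zeta$ so that the nonleading coefficients of its minimal polynomial $\Pi$ have positive value. Choose $\zeta_0\in F$ close to $\zeta$, so that
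$$v(\zeta_0)>0,\qquad v(\Pi(\zeta_0))>2v(\Pi'(\zeta_0)).$$
These finitely many inequalities persist for $w_\lambda$ when $\lambda$ is near $\lambda_0$. Hensel's lemma then embeds $F(\zeta)$ in $F^h_{w_\lambda}$. Injective maps are dense in $\mathcal U$, so the claim follows.

Fix such a $\lambda$. Put $w'=w_\lambda$ and $E'=\tilde F^h_{w'}$, so that $\operatorname{Gal}(E'/F^h_{w'})=\Delta$. Define
$$\varphi'_a=w'(f_a)/d_a+\lambda(c_a).$$
For every recorded root element $u$, we have $\varphi'_a(u)=\lambda\varphi_a(u)$. We now transfer the configuration to $E'$ in four steps.

**1. The torus $S$ is maximal split over $E'$.** By Lemma 4.2, every $D_i\otimes E'$ is a division ring. For $i=0$, this shows that the split rank of the centre of $M$ is unchanged. For $i>0$, it shows that the Galois orbits on the Dynkin diagram are unchanged and that $\alpha_{X_i}$ stays nonzero. So $M^{\mathrm{der}}$ is anisotropic over $E'$.

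**2. The family $(\varphi'_a)$ is a compatible valuation of the root datum over $E'$.** By (6.2) over $E'$, a compatible valuation differs from $(\varphi'_a)$ by constants $\epsilon_a$. Both families satisfy (6.1) on the elements in (b). Hence
$$\epsilon_{s_a(b)}=\epsilon_b-\langle b,a^\vee\rangle\epsilon_a .$$
A change of origin makes $\epsilon$ vanish on the simple roots, and then on all roots. Let $o'$ be the origin that $(\varphi'_a)$ defines in the building of $G(E')$.

**3. The group $\Delta$ fixes $o'$.** The words in (c) show that $g_\sigma$ fixes $o'$. Transport by $\tilde\sigma$ changes $(\varphi'_a)$ by constants, and these vanish because (6.5) persists. So $\tilde\sigma$ fixes $o'$, and so does $\sigma$.

**4. The germ at $o'$ of any point of $Y(E')$ is the germ of a point of $Y_1$.** Write $U'_{a,\gamma}$ for the filtration defined by $\varphi'_a$. By (d), the elements of $\mathcal R_{a,\gamma}$ have distinct classes in $U'_{a,\lambda\gamma}/U'_{a,\lambda\gamma+}$. As $\lambda$ is injective, the numbers $\lambda\gamma$ lie in distinct cosets of $\lambda\Gamma$. The fields $E$ and $E'$ have the same residue field, so by (4.1) the product of all the indices is the same for both. Hence there are no further classes over $E'$. In particular, $\mathcal R_{a,0}$ represents all of $U'_{a,0}/U'_{a,0+}$. The assertion now follows from (B1) and (B2) over $E'$.

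To conclude, take a point of $Y(F^h_{w'})$. By step 3, its germ at $o'$ is fixed by $\Delta$. By step 4, this is the germ of some $y\in Y_1$. So $y$ and $\sigma y$ have the same germ at $o'$ for every $\sigma\in\Delta$.

The expressions recorded in (e) are expressions of the form (6.4) for $w'$ as well as for $w$. Thus $z=z'$ in each of them, and $y$ and $\sigma y$ also have the same germ at $o$. Lemma 6.1 gives $Y(F_w)\ne\emptyset$.

Hence $Y$ has a point at every rank one valuation, and Theorem 1.1 gives $Y(F)\ne\emptyset$. This proves Theorem A. ∎
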